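\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{qn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notn}{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
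\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}

\title{From Connectivity to Algorithms:\\ Sampling Random Monotone $k$-SAT at Every Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether a connected solution space can be sampled efficiently, for the random CNFs whose solution space is always connected: the monotone ones. We prove that for all large $k$ and \emph{every} clause density $\alpha$, with high probability the single-site Glauber dynamics on the solutions of a random monotone $k$-CNF mixes in polynomial time from almost every starting solution. The same holds for every $k\ge2$ once $\alpha$ exceeds an absolute constant. Earlier mixing results for random monotone formulas of large width stop at degree $O(2^k/k)$, and in the worst case sampling is intractable from degree $5\cdot 2^{k/2}$.

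We also give an algorithm that samples and approximately counts the solutions in polynomial time, with an exponent that depends on neither $k$ nor $\alpha$. The proof replaces correlation decay by a cavity recursion for the part of a function that the dynamics is slow to forget. The randomness of the clauses makes the terms of this recursion orthogonal, and it contracts at every density.
\end{abstract}

\section{Introduction}

\subsection{Motivation and background}

A random constraint satisfaction problem (CSP) is expected to pass through several phases as its density grows~\cite{KMR07}. In the first phase almost all solutions belong to one well connected set, and local Markov chains should equilibrate quickly. Later the solutions shatter into many distant clusters~\cite{ACO08}, and such chains get stuck.

Chen, Mani and Moitra~\cite{CMM23} proposed that connectivity and efficient sampling are two faces of one phenomenon. They used tools from sampling to find a giant component of solutions in sparse random $k$-CNFs, and they ended with three conjectures. The first two extend connectivity and looseness up to the clustering threshold, and were recently proved by Wang, Yin, Yu and Zhang~\cite{WYYZ26}. The third~\cite[Conjecture~1.10]{CMM23} goes from geometry back to algorithms. It says that a CSP whose solutions are connected by moves of size $O(\log n)$ has a polynomial time approximate sampler.

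Monotone formulas, in which no literal is negated, are a severe test of this conjecture. Their solutions are connected by single flips at every density, since one can always walk to the all-true assignment. Yet unless $\mathsf{NP}=\mathsf{RP}$, their solutions cannot be approximately counted or sampled once a variable may lie in $5\cdot2^{k/2}$ clauses~\cite{BGGGS19}. So the conjecture can only be true for typical instances. For random monotone formulas it then makes a strong prediction, namely that sampling has no threshold at all.

What is known falls far short of this. Hermon, Sly and Zhang~\cite{HSZ19} proved rapid mixing for random regular monotone formulas of degree at most $c2^k/k$. This is the order at which uniqueness fails on the infinite tree, so arguments based on worst-case decay of correlations cannot go much further. At degree $\Theta(2^k)$ the problem is hard even if no two clauses share more than one variable~\cite{QW24}.

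\begin{qn}\label{q:main}
Is there a density at which the solutions of a random monotone $k$-CNF become hard to sample? Is there one at which the random walk by single flips slows down?
\end{qn}

For large $k$ we show that the answer to the first question is no, and that the answer to the second is no for a walk started at a typical solution.

\subsection{Main results}

The width $k\ge2$ and the density $\alpha>0$ are fixed, and $n\to\infty$.

\begin{notn}
\begin{itemize}
\item A \emph{random monotone $k$-CNF} $\Phi$ on the variables $[n]$ contains each of the $\binom nk$ monotone clauses independently with probability $p=\alpha n/\binom nk$. Its expected degree is $d=k\alpha$.
\item We identify an assignment with its set $\sigma$ of \emph{false} variables. Thus $\sigma$ is a solution if it contains no clause, that is, if it is an independent set of the clause hypergraph.
\item $\Omega$ is the set of solutions, $\mu$ is the uniform distribution on $\Omega$, and $Z_s$ is the number of solutions with $|\sigma|=s$.
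\item We define $y>0$ and $\rho\in(0,1/2)$ by $\rho=1/(1+e^y)$ and $y=d\rho^{k-1}$. We will see that a typical solution has about $\rho n$ false variables.
\end{itemize}
\end{notn}

\begin{defn}[Glauber dynamics]
One step of the \emph{Glauber dynamics} for a distribution $\nu$ on assignments picks a uniformly random variable and resamples it from $\nu$ conditioned on all the others. We write $P$ for the transition matrix when $\nu=\mu$.
\end{defn}

\begin{thm}[Mixing]\label{t:mixing}
There is an absolute constant $C_*$ such that the following holds whenever $\max\{k,\alpha\}\ge C_*$. For every $a\ge1$ there is $b=b(k,\alpha,a)$ such that, for large $n$, with probability at least $1-n^{-a}$ over $\Phi$, all but an $n^{-a}$ fraction of the solutions $\sigma$ satisfy
\[
\dtv\big(P^T(\sigma,\cdot),\mu\big)\le n^{-a}\qquad\text{for all } T\ge n^b .
\]
\end{thm}

In particular, when $k\ge C_*$ there is no restriction on the density. Our second result needs no starting solution.

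\begin{thm}[Sampling and counting]\label{t:sampling}
Let $\max\{k,\alpha\}\ge C_*$ and $a\ge1$. There is a randomized algorithm with running time $n^{Ca}$, where $C$ is an absolute constant, such that for large $n$, with probability at least $1-n^{-a}$ over $\Phi$,
\begin{enumerate}[(1)]
\item it outputs a sample within total variation distance $n^{-a}$ of $\mu$;
\item it estimates $|\Omega|$ within a factor $1\pm n^{-a}$, with probability at least $1-n^{-a}$;
\item it performs both tasks for the solutions with exactly $s$ false variables, for any given $s\le\rho n$.
\end{enumerate}
\end{thm}

The range in (3) is as large as one can expect. For fixed $k$ and $d\to\infty$,
\[
\rho=(1+o(1))\left(\frac{\ln d}{(k-1)d}\right)^{1/(k-1)}.
\]
Low-degree algorithms cannot even \emph{find} independent sets whose density is a constant factor larger~\cite{DW24}, and for $k=2$ this is the density at which the independent sets of a given size shatter~\cite{COE15}.

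\begin{rem}
The event that $\Phi$ has exactly $\lfloor\alpha n\rfloor$ clauses has probability of order $n^{-1/2}$. Since $a$ is arbitrary, both theorems also hold for a uniformly random monotone formula with that many clauses.
\end{rem}

Monotonicity is essential to our proof. We do not prove rapid mixing for random $k$-SAT with signs, nor from worst-case starts; see Section~\ref{s:open}.

\subsection{Main techniques}

We prove a weak Poincar\'e inequality, which says that a bounded function that rarely changes under single flips is nearly constant. To do so we reveal the false variables of a random solution gradually, as in the field dynamics~\cite{CFYZ21,CE22}. It then suffices to show that, at every stage, such a function is almost uncorrelated with each unrevealed variable.

The usual way to control these correlations is to bound the covariance matrix of the variables. We instead measure the \emph{slow part} of the indicator that $v$ is false, by a quadratic form $Q$ built from the resolvent of the dynamics (Definition~\ref{d:slow}). We can afford to lose polynomial factors in the time scale, so an average over $v$ suffices and no operator norm is needed.

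The heart of the paper is a cavity recursion for $Q$ (Proposition~\ref{p:decay}). One flip turns the event ``$v$ is false'' into the event ``$v$ could be made false,'' which concerns the formula with $v$ deleted. The form $Q$ of that smaller formula is independent of the clauses at $v$. When we expand the event in those clauses, all cross terms therefore vanish in expectation, however complicated the slow modes are. Each remaining term involves some number $j$ of other variables. We reduce it to single variables at a cost of $j^2$, and we gain a factor exponentially small in $j$ by flipping these variables to true. If $k$ or the density is large, then $j$ is typically large, except near the end of the revealing process, where a separate prefactor is small. So the recursion contracts throughout.

One term of the expansion does not contract. A larger solution blocks more variables, and this feedback through $|\sigma|$ is strong at high density. We cancel it by reweighting solutions according to their size, as in the posterior of a planted model (compare~\cite{DKMZ11}). We then return to the uniform measure by an indirect argument. The recursion tolerates a slight \emph{over}compensation. The overcompensated measure has no bottleneck in $|\sigma|$, and this forces the size to have Gaussian tails under the exactly compensated one. The latter is then polynomially comparable to $\mu$ outside a negligible set.

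\subsection{Previous work}

\subsubsection{Connectivity}
For random $k$-SAT with signs, shattering begins near density $2^k\ln k/k$~\cite{ACO08}. Giant components were found at exponentially smaller densities in~\cite{CMM23,CGG24}, and up to the reconstruction threshold in~\cite{WYYZ26}. These results provide paths between solutions but no bound on mixing. Polynomial time samplers are known up to density $2^k/\mathrm{poly}(k)$~\cite{CLW25,HLY26}.

\subsubsection{Sampling}
For monotone formulas of bounded degree, the Glauber dynamics mixes rapidly up to degree $c2^{k/2}$~\cite{HSZ19}, which matches the hardness result of~\cite{BGGGS19} up to the constant. The bound $c2^k/k$ of~\cite{HSZ19} is the best we know for random monotone formulas of large width. It holds from every start, while Theorem~\ref{t:mixing} concerns typical starts.

When $k=2$, the measure $\mu$ is the hard-core model at fugacity $1$. On random $d$-regular graphs, Chen, Chen, Chen, Yin and Zhang~\cite{CCCYZ25} proved rapid mixing at fugacity $O(1/\sqrt d)$, well beyond uniqueness, and suggested that it persists up to the reconstruction threshold. See~\cite{GJM26} for a simpler proof and~\cite{Sch26} for results beyond uniqueness on $G(n,d/n)$. Chen, Wang and Zhang~\cite{CWZ26} obtain counting algorithms on random regular graphs from zero-freeness, and leave sampling and $G(n,d/n)$ open. For colorings of $G(n,d/n)$, Galanis and Zhang~\cite{GZ26} give a sampler down to the non-reconstruction threshold.

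\subsubsection{Weak Poincar\'e inequalities}
These inequalities are studied systematically in~\cite{RW01}. Their use together with localization and annealing is due to Huang, Mohanty, Rajaraman and Wu~\cite{HMRW24}; see also~\cite{DHMR26,GS26}. Resolvent norms are a classical tool for reversible chains~\cite{KV86}, and deleting one variable is the cavity method~\cite{MM09}. Our use of entropy production in Appendix~\ref{a:missing} follows~\cite{LMR24}, where it is also asked whether the cavity method applies to locally stationary distributions. To our knowledge, the recursion for resolvent norms and the overcompensation argument are new.

\subsection{Open questions}\label{s:open}

The most important remaining case is that of signed formulas.

\begin{conj}
For $\alpha\le(1-o_k(1))2^k\ln k/k$, the Glauber dynamics on the solutions of a random $k$-CNF with uniformly random signs mixes in polynomial time from almost every solution.
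\end{conj}

Two steps of our proof fail there. A solution of the formula with one variable deleted need not extend to a solution of the whole formula. Moreover, revealing variables leads through a clustered phase even when the original formula is not clustered~\cite{CP12}.

\begin{conj}
Theorem~\ref{t:mixing} holds for all $k\ge2$ and all $\alpha>0$. For large $k$ it holds from every starting solution.
\end{conj}

\subsection{Organization}
Section~\ref{s:reweighted} defines the reweighted measures and proves a weak Poincar\'e inequality for them. Section~\ref{s:uniform} transfers it to $\mu$ and proves Theorems~\ref{t:mixing} and~\ref{t:sampling}. Appendix~\ref{a:sizes} locates the size of a typical solution, and Appendix~\ref{a:missing} proves two auxiliary lemmas.

\section{Reweighted monotone CNFs}\label{s:reweighted}

\subsection{Preliminaries}

We have $y(1+e^y)^{k-1}=d$. So by taking $C_*$ large we may assume throughout that $k+y$ exceeds any given absolute constant. We also assume that $n$ is large. In this section $C$ denotes an absolute constant. Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $k,\alpha,a$, but on no other parameter.

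\begin{notn}
\begin{itemize}
\item We write $\sigma+v$ and $\sigma-v$ for $\sigma\cup\{v\}$ and $\sigma\setminus\{v\}$. The function $\ind_U$ is the indicator of $U\subseteq\sigma$, and $\ind_v=\ind_{\{v\}}$. For a distribution $\nu$ we put $\nu[s]=\nu(|\sigma|=s)$.
\item Let $h(s)=-\binom s{k-1}\ln(1-p)$ and $H(s)=\sum_{j<s}h(j)=-\binom sk\ln(1-p)$. Then
\[
\E Z_s=\binom ns e^{-H(s)},\qquad h(s)=d(s/n)^{k-1}+O(1/n),\qquad 0\le h(s+1)-h(s)=O(1/n).
\]
\item We fix
\[
\beta=\frac34,\quad \delta=\frac1{100k(1+y)},\quad M=\lfloor(1+\delta)\rho n\rfloor,\quad z_+=\Big(1+\frac\delta2\Big)e^{-y},\quad \eps_+=\delta^{10}\rho .
\]
Note that $y\le h(M)\le y+0.03$ and $z_+\le3\rho$.
\end{itemize}
\end{notn}

\begin{defn}[Reweighted measure]
Let $0<z\le z_+$ and $\eps\in\{0,\eps_+\}$. Define $W=W_{z,\eps}$ by $W(0)=1$ and
\[
W(s+1)=W(s)\,z\,e^{h(s)}\phi(s),\qquad \phi(s)=\Big(1+\frac{\eps s}n\Big)\ind\{s<M\}.
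\]
For a monotone formula $\Psi$ on at most $n$ variables, let $\mcZ(\Psi)$ be the sum of $W(|\sigma|)$ over its solutions. Let $\pi_{z,\eps}(\sigma)=W(|\sigma|)/\mcZ(\Phi)$ for $\sigma\in\Omega$.
\end{defn}

Write $\Psi-v$ for $\Psi$ with the variable $v$ and all its clauses deleted. Its solutions are the solutions of $\Psi$ that avoid $v$. Our choice of constants gives
\begin{equation}\label{e:ratio}
ze^{h(M)}\le2,\qquad W(s+1)\le2W(s),\qquad \mcZ(\Psi-v)\le\mcZ(\Psi)\le3\mcZ(\Psi-v).
\end{equation}

The cap at $M$ is harmless, by the following lemma, which is proved in Appendix~\ref{a:sizes}.

\begin{lemma}[Sizes]\label{l:sizes}
With probability $1-e^{-\Omega(n)}$ over $\Phi$, each of the following is $e^{-\Omega(n)}$:
\begin{enumerate}[(a)]
\item $\pi_{z,\eps}\big(|\sigma|>(1+2\delta/3)\rho n\big)$, uniformly in $0<z\le z_+$ and $\eps\in\{0,\eps_+\}$;
\item $\pi_{z_+,\eps_+}\big(|\sigma|<(1+\delta/8)\rho n\big)$;
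\item $\mu\big(\big||\sigma|-\rho n\big|>\delta^3\rho n\big)$.
\end{enumerate}
\end{lemma}

We next expand the event that a variable can be made false. Let $\Psi$ contain each clause on its variables independently with probability $p$, and fix a variable $v$. For a $(k-1)$-set $e$ of other variables, let $x_e$ indicate that $e+v$ is a clause, and put $\chi_e=(p-x_e)/(1-p)$. For a family $\mcF$ of such sets, put $\chi_\mcF=\prod_{e\in\mcF}\chi_e$. The variables $\chi_\mcF$ are independent of $\Psi-v$ and pairwise orthogonal, with $\E\chi_\mcF^2=(p/(1-p))^{|\mcF|}$. For a solution $\sigma$ of $\Psi-v$,
\begin{equation}\label{e:expand}
\Lambda_v(\sigma):=e^{h(|\sigma|)}\ind\{\sigma+v\text{ is a solution of }\Psi\}
=\prod_{e\in\binom{\sigma}{k-1}}(1+\chi_e)=\sum_{\mcF}\chi_\mcF\,\ind_{\bigcup\mcF}(\sigma).
\end{equation}

\begin{defn}
Choose each $(k-1)$-subset of $[M]$ independently with probability $p$. For $0\le i\le M$, let $X_i$ be the number of elements of $\{i+1,\dots,M\}$ that lie in a chosen set.
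\end{defn}

The probability of choosing exactly the family $\mcF$ is $e^{-h(M)}(p/(1-p))^{|\mcF|}$. By symmetry, if $\tau$ and $U$ are disjoint sets of variables other than $v$, of sizes $i$ and $j$ with $i+j\le M$, then
\begin{equation}\label{e:count}
\sum_{\mcF:\ (\bigcup\mcF)\setminus\tau=U}\E\chi_\mcF^2=e^{h(M)}\,\P(X_i=j)\Big/\binom{M-i}{j}.
\end{equation}
The next lemma is the only source of smallness in the paper. It is proved in Appendix~\ref{a:missing}.

\begin{lemma}\label{l:X}
For $0\le i\le M$ and $q=1-i/M$,
\[
q\,\E\big[X_i^2\beta^{X_i/2}\big]\le \frac{C}{\sqrt{k+y}},\qquad
\E\big[\beta^{X_0}\ind\{X_0\ge1\}\big]\le e^{-(k+y)/15},\qquad
\E\beta^{-X_i}=O(1).
\]
\end{lemma}

\subsection{A weak Poincar\'e inequality for the reweighted measure}

\begin{defn}
For a distribution $\nu$ on $\Omega$, let
\[
\mcE_\nu(f)=\sum_\sigma\nu(\sigma)\sum_{v\in\sigma}\big(f(\sigma)-f(\sigma-v)\big)^2 .
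\]
We say that $\nu$ satisfies $\WP(A,\zeta)$ if $\Var_\nu f\le\zeta+A\,\mcE_\nu(f)$ for every $f:\Omega\to[0,1]$.
\end{defn}

\begin{thm}\label{t:wp}
Let $a\ge1$ and let $n$ be large in terms of $k,\alpha,a$. For each $0<z\le z_+$ and $\eps\in\{0,\eps_+\}$, with probability at least $1-n^{-a}$ the measure $\pi_{z,\eps}$ satisfies $\WP(n^{8a+8},n^{-a})$.
\end{thm}

We fix $z$ and $\eps$ for the rest of the section, and write $\pi=\pi_{z,\eps}$.

\subsubsection{Pinnings and slow parts}

Let $t\in(0,1]$ and $w(\sigma)=W(|\sigma|)t^{|\sigma|}$. For a monotone formula $\Psi$ and a set $\tau$ of its variables, let $\Omega^\tau$ be the set of solutions with $\tau\subseteq\sigma$ and $|\sigma|\le M$. For functions on $\Omega^\tau$ put
\[
\ip fg=\sum_{\sigma\in\Omega^\tau}w(\sigma)f(\sigma)g(\sigma),\qquad
\mcE^\tau(f)=\sum_{\sigma\in\Omega^\tau}w(\sigma)\sum_{v\in\sigma\setminus\tau}\big(f(\sigma)-f(\sigma-v)\big)^2 .
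\]
Let $\omega(\tau)=\ip11$ be the total weight of $\Omega^\tau$, and let $\bar g=\ip g1/\omega(\tau)$. By~\eqref{e:ratio}, for $v\in\sigma\setminus\tau$,
\begin{equation}\label{e:marg}
w(\sigma)\le2t\,w(\sigma-v),\qquad\text{and hence}\qquad \omega(\tau+v)\le\min\{2t,\beta\}\,\omega(\tau).
\end{equation}

\begin{defn}[Slow part]\label{d:slow}
For an integer $\ell\ge0$ and a function $g$ on $\Omega^\tau$, let
\[
Q^\tau_\ell(g)=\sup_f\Big\{2\ip f{g-\bar g}-\ip ff-\beta^{-\ell}\mcE^\tau(f)\Big\}.
\]
If $\Omega^\tau$ is empty we put $Q_\ell^\tau=0$.
\end{defn}

If $L$ is the operator with $\ip f{Lf}=\mcE^\tau(f)$, then $Q_\ell^\tau(g)=\ip{g-\bar g}{(1+\beta^{-\ell}L)^{-1}(g-\bar g)}$. Thus $Q_\ell^\tau$ is a positive semidefinite quadratic form that is unchanged by adding constants to $g$. It is nonincreasing in $\ell$, and
\begin{equation}\label{e:dual}
Q_\ell^\tau(g)\le\ip gg,\qquad
\ip f{g-\bar g}^2\le Q_\ell^\tau(g)\big(\ip ff+\beta^{-\ell}\mcE^\tau(f)\big).
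\end{equation}

We average over pinnings. For $i+j\le M$, define
\[
S_j(i,\ell)=\frac{1}{\binom Mi\binom{M-i}j}\sum_{|\tau|=i}\ \sum_{\substack{|U|=j\\ U\cap\tau=\emptyset}}Q^\tau_\ell(\ind_U),\qquad
B(i)=\sum_{\sigma}w(\sigma)\frac{\binom{|\sigma|}i}{\binom Mi},\qquad
B_\partial=\sum_{|\sigma|=M}w(\sigma),
\]
where $\sigma$ ranges over solutions of $\Psi$. Put $S_j(i,\ell)=0$ if $i+j>M$, and note that $S_0=0$. The quantity $B(i)$ is nonincreasing in $i$. The first bound in~\eqref{e:dual} gives
\begin{equation}\label{e:trivial}
S_j(i,\ell)\le\frac{1}{\binom Mi\binom{M-i}j}\sum_{\tau,U}\omega(\tau\cup U)\le B(i).
\end{equation}

Now let $\Psi$ be random on $N\le n$ variables, with the same $p$, $W$ and $M$. Write
\[
\mathsf S^N_j(i,\ell)=\E\frac{S_j(i,\ell)}{\mcZ(\Psi)},\qquad
\mathsf B^N(i)=\E\frac{B(i)}{\mcZ(\Psi)},\qquad
\mathsf B^N_\partial=\E\frac{B_\partial}{\mcZ(\Psi)}.
\]
By~\eqref{e:ratio} we have $\mathsf B^{N-1}(i)\le3\mathsf B^N(i)$ and $\mathsf B_\partial^{N-1}\le3\mathsf B_\partial^N$. Our main estimate improves~\eqref{e:trivial} by the square root of the time scale $\beta^{-\ell}$.

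\begin{prop}\label{p:decay}
There is $D=D(k,\alpha)$ such that for all $N\le n$, all $t\in(0,1]$, and all integers $i,\ell\ge0$ with $i+\ell\le(1-t/2)M$,
\[
\mathsf S_1^N(i,\ell)\le D\big(\beta^{\ell/2}\,\mathsf B^N(i)+\mathsf B_\partial^N\big).
\]
\end{prop}

We first deduce Theorem~\ref{t:wp}, and then prove the proposition.

\subsubsection{Localization}

\begin{proof}[Proof of Theorem~\ref{t:wp}]
Take $\Psi=\Phi$ and $\mcZ=\mcZ(\Phi)$. Draw $\sigma\sim\pi$, give each element of $\sigma$ an independent uniform label in $[0,1]$, and let $\tau_t$ be the set of elements whose label exceeds $t$. With $\theta=(1-t)/t$,
\begin{equation}\label{e:joint}
\P(\sigma,\ \tau_t=\tau)=\theta^{|\tau|}w(\sigma)/\mcZ\qquad(\sigma\in\Omega^\tau).
\end{equation}
So given $\tau_t=\tau$, the law of $\sigma$ is proportional to $w$ on $\Omega^\tau$.

Fix $f:\Omega\to[0,1]$ and let $V(t)=\E\Var(f\mid\tau_t)$, with $\Phi$ held fixed. Then $V(1)=\Var_\pi f$ and $V(t)\to0$ as $t\to0$. Write $m_v=\P(v\in\sigma\mid\tau_t)$ and $c_v=\Cov(f,\ind_v\mid\tau_t)$. As $t$ decreases, a variable $v\notin\tau_t$ is revealed at rate $m_v/t$, and the martingale $\E[f\mid\tau_t]$ then jumps by $c_v/m_v$. Between jumps it varies smoothly. Since $|c_v|\le m_v\le2t$,
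\begin{equation}\label{e:deriv}
V'(t)=\frac1t\,\E\sum_{v\notin\tau_t,\ m_v>0}\frac{c_v^2}{m_v}\le\frac1t\,\E\sum_{v\notin\tau_t}|c_v|\le2n .
\end{equation}

Let $b=8a+8$, and choose $\ell=O(\log n)$ so that $K=\beta^{-\ell}$ lies in $[n^b,2n^b]$. Call $\tau$ \emph{good} if $|\tau|+\ell\le(1-t/2)M$. Define
\[
R_t=\P(\tau_t\text{ is not good}),\qquad
Y_t=\frac1\mcZ\sum_{\tau\text{ good}}\theta^{|\tau|}\sum_{v\notin\tau}Q_\ell^\tau(\ind_v).
\]
These depend on $\Phi$ but not on $f$. By~\eqref{e:joint},
\[
\frac1\mcZ\sum_\tau\theta^{|\tau|}\omega(\tau)=1,\qquad\frac1\mcZ\sum_\tau\theta^{|\tau|}\mcE^\tau(f)=t\,\mcE_\pi(f).
\]
On the event $\tau_t=\tau$ we have $\omega(\tau)c_v=\ip f{\ind_v-m_v}$ and $\ip ff\le\omega(\tau)$. So~\eqref{e:dual} and the Cauchy--Schwarz inequality give
\[
\E\sum_{v\notin\tau_t}|c_v|\le\sqrt{nY_t}\,\sqrt{1+K\mcE_\pi(f)}+nR_t .
\]
We integrate~\eqref{e:deriv}, using the bound $2n$ for $t\le n^{-b}$, and obtain
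\begin{equation}\label{e:Xi}
\Var_\pi f\le\Xi\sqrt{1+K\mcE_\pi(f)},\qquad
\Xi=2n^{1-b}+\int_{n^{-b}}^1\big(\sqrt{nY_t}+nR_t\big)\frac{dt}t .
\end{equation}

It remains to average over $\Phi$. Put $M_1=(1+2\delta/3)\rho n$. If $|\sigma|\le M_1$, then Hoeffding's inequality gives $|\tau_t|\le(1-t)M_1+n^{2/3}$ except with probability $e^{-2n^{1/3}}$. Such a $\tau_t$ is good, because $(1-t/2)M-(1-t)M_1\ge(M-M_1)/2=\Omega(n)$. By Lemma~\ref{l:sizes}(a), $\E R_t\le e^{-n^{1/3}}$.

Next, $1+\theta=1/t$, so the binomial theorem gives
\[
\sum_i\theta^i\binom Mi\mathsf B^n(i)=1,\qquad
\sum_i\theta^i\binom Mi\mathsf B^n_\partial=\E\,\pi[M]=e^{-\Omega(n)}.
\]
Proposition~\ref{p:decay} now yields $\E Y_t\le nD(K^{-1/2}+e^{-\Omega(n)})$. Hence $\E\,\Xi=O(n^{1-b/4}\log n)\le n^{-2a}$. By Markov's inequality $\Xi\le n^{-a}$ with probability at least $1-n^{-a}$, and then~\eqref{e:Xi} gives $\Var_\pi f\le n^{-a}+n^b\mcE_\pi(f)$ for all $f$.
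\end{proof}

\subsubsection{The cavity recursion}

Proposition~\ref{p:decay} follows from two lemmas. The first passes from one variable to several variables of a smaller formula.

\begin{lemma}\label{l:cavity}
Let $1\le N\le n$ and $q=1-i/M\ge t/2$. Then, with the expectation taken over $X=X_i$,
\[
\mathsf S_1^N(i,\ell)\le24q\;\E\Big[12\,\mathsf S^{N-1}_X(i,\ell)+3\eps^2\,\mathsf S^{N-1}_{X+1}(i,\ell)+12\,\mathsf B^{N-1}_\partial\Big]+\beta^\ell\,\mathsf B^N(i).
\]
\end{lemma}

The second passes from several variables back to one. It holds for every formula.

\begin{lemma}\label{l:many}
If $1\le j\le\ell$ and $i+j\le M$, then
\[
S_j(i,\ell)\le j\beta^{j-1}\sum_{r=1}^jS_1(i+r-1,\ell-j).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:decay}]
We use induction on $N$, for all admissible $i$ and $\ell$ at once. The case $N=0$ is trivial. Let $\Theta=\beta^{\ell/2}\mathsf B^N(i)+\mathsf B^N_\partial$.

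Suppose $1\le j\le\ell$. The pairs $(i+r-1,\ell-j)$ in Lemma~\ref{l:many} are admissible, so the induction hypothesis gives
\[
\mathsf S_j^{N-1}(i,\ell)\le j^2\beta^{j-1}\cdot D\cdot3\beta^{-j/2}\,\Theta=4Dj^2\beta^{j/2}\,\Theta .
\]
If $j>\ell$, then~\eqref{e:trivial} gives $\mathsf S_j^{N-1}(i,\ell)\le3\mathsf B^N(i)\le3\beta^{-j}\Theta$. Thus for all $j\ge0$,
\[
\mathsf S_j^{N-1}(i,\ell)\le\big(4Dj^2\beta^{j/2}+3\beta^{-j}\big)\Theta .
\]
We substitute this into Lemma~\ref{l:cavity}. Since $j^2\beta^{j/2}$ is bounded, Lemma~\ref{l:X} gives
\[
\mathsf S_1^N(i,\ell)\le(\kappa D+D_0)\,\Theta,\qquad
\kappa=Cq\,\E\big[X_i^2\beta^{X_i/2}\big]+C\eps^2 ,
\]
where $D_0$ depends only on $k$ and $\alpha$. For $k+y$ large, Lemma~\ref{l:X} and $\eps\le\delta$ give $\kappa\le1/2$. The induction closes with $D=2D_0$.
\end{proof}

\subsubsection{Proof of Lemmas~\ref{l:cavity} and~\ref{l:many}}

\begin{proof}[Proof of Lemma~\ref{l:cavity}]
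Fix $v$ and a set $\tau\not\ni v$ of size $i$. Write $\widehat Q$ for the form $Q_\ell^\tau$ of the formula $\Psi-v$.

\emph{Step 1: flipping $v$.} We claim that
\begin{equation}\label{e:flip}
Q_\ell^\tau(\ind_v)\le(zt)^2\,\widehat Q(\Lambda_v\phi)+\beta^\ell\,\omega(\tau+v),
\end{equation}
where $\phi$ stands for $\phi(|\sigma|)$. We may assume that $\Omega^\tau$ is nonempty. Let $m=\omega(\tau+v)/\omega(\tau)$ and $g=zt\Lambda_v\phi$. For $\sigma\in\Omega^\tau$ avoiding $v$, the product $w(\sigma)g(\sigma)$ equals $w(\sigma+v)$ if $\sigma+v\in\Omega^\tau$, and is zero otherwise. So for any $f$,
\[
\ip f{\ind_v-m}=(1-m)\sum_{\sigma\ni v}w(\sigma)\big(f(\sigma)-f(\sigma-v)\big)
+\sum_{\sigma\not\ni v}w(\sigma)f(\sigma)\big((1-m)g(\sigma)-m\big).
\]
Taking $f=1$ shows that $(1-m)g-m$ has mean zero on the space of $\Psi-v$. It therefore equals $(1-m)(g-\bar g)$ there.

Let $f_0$ be the restriction of $f$ to that space, and put $\Delta(\sigma)=f(\sigma)-f(\sigma-v)$. Then $\ip ff\ge\ip{f_0}{f_0}$ and $\mcE^\tau(f)\ge\mcE^\tau(f_0)+\sum_{\sigma\ni v}w(\sigma)\Delta(\sigma)^2$. The expression in Definition~\ref{d:slow} is thus at most
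\[
\widehat Q\big((1-m)g\big)+\sum_{\sigma\ni v}w(\sigma)\big(2|\Delta(\sigma)|-\beta^{-\ell}\Delta(\sigma)^2\big)\le\widehat Q(g)+\beta^\ell\omega(\tau+v),
\]
which proves~\eqref{e:flip}.

\emph{Step 2: averaging over the clauses at $v$.} The quadratic form $\widehat Q$ is determined by $\Psi-v$. On its domain $\ind_{\bigcup\mcF}=\ind_{(\bigcup\mcF)\setminus\tau}$. By~\eqref{e:expand}, orthogonality and~\eqref{e:count},
\begin{equation}\label{e:orth}
\E\big[\widehat Q(\Lambda_v\phi)\mid\Psi-v\big]
=e^{h(M)}\sum_{j=0}^{M-i}\frac{\P(X_i=j)}{\binom{M-i}j}\sum_{\substack{|U|=j\\U\cap\tau=\emptyset}}\widehat Q(\ind_U\phi).
\end{equation}
Sets $U$ with $|U|>M-i$ do not appear, because $\ind_U$ then vanishes.

\emph{Step 3: removing $\phi$.} For $|U|=j$,
\[
\ind_U\phi=\Big(1+\frac{\eps(i+j)}n\Big)\ind_U+\frac\eps n\sum_{u\notin\tau\cup U}\ind_{U+u}-\Big(1+\frac{\eps M}n\Big)\ind_U\ind\{|\sigma|=M\}.
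\]
The Cauchy--Schwarz inequality and~\eqref{e:dual} give
\[
\widehat Q(\ind_U\phi)\le12\,\widehat Q(\ind_U)+\frac{3\eps^2}n\sum_{u\notin\tau\cup U}\widehat Q(\ind_{U+u})+12\sum_{\substack{|\sigma|=M\\ \sigma\supseteq\tau\cup U}}w(\sigma).
\]
Sum this over $\tau$ and $U$, and divide by $\binom Mi\binom{M-i}j$. Since $(j+1)\binom{M-i}{j+1}\le n\binom{M-i}j$, the result is at most $12S_j(i,\ell)+3\eps^2S_{j+1}(i,\ell)+12B_\partial$, all evaluated for $\Psi-v$.

\emph{Step 4: summing.} Sum~\eqref{e:flip} over $v$ and $\tau$, divide by $\binom Mi(M-i)\mcZ(\Psi)$, and take expectations. By~\eqref{e:trivial}, the last term of~\eqref{e:flip} contributes at most $\beta^\ell\mathsf B^N(i)$. In the first term we replace $\mcZ(\Psi)$ by the smaller quantity $\mcZ(\Psi-v)$, which does not depend on the clauses at $v$, and we apply~\eqref{e:orth} and Step~3. There are at most $n$ choices of $v$, so the prefactor is at most
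\[
\frac{n(zt)^2e^{h(M)}}{M-i}=ze^{h(M)}\cdot\frac{nz}M\cdot\frac{t^2}q\le2\cdot3\cdot4q .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:many}]
We first show that each pinned variable gains a factor $\beta$. Let $u\notin\tau$ and $\ell\ge1$, and let $g$ be supported on $\Omega^{\tau+u}$ with $\ip g1=0$. We claim that
\begin{equation}\label{e:gain}
Q_\ell^\tau(g)\le\beta\,Q^{\tau+u}_{\ell-1}(g).
\end{equation}
Let $f_1$ be the restriction of $f$ to $\Omega^{\tau+u}$. For real $x,x'$ we have $x^2+x'^2/2+(x-x')^2\ge\frac43x^2$. Apply this with $x=f(\sigma)$ and $x'=f(\sigma-u)$ for each $\sigma\in\Omega^{\tau+u}$, and use $w(\sigma-u)\ge w(\sigma)/2$. This gives
\[
\ip ff+\beta^{-\ell}\mcE^\tau(f)\ge\beta^{-1}\Big(\ip{f_1}{f_1}+\beta^{-(\ell-1)}\mcE^{\tau+u}(f_1)\Big).
\]
Since $\ip fg=\ip{f_1}g$, inequality~\eqref{e:gain} follows from Definition~\ref{d:slow}.

Now let $u_1,\dots,u_j$ be distinct variables outside $\tau$, and put $\tau_r=\tau\cup\{u_1,\dots,u_r\}$. We may assume $\omega(\tau_j)>0$, as otherwise $\ind_{\tau_j}=0$. The function
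\[
g_r=\ind_{\tau_r}-\frac{\omega(\tau_r)}{\omega(\tau_{r-1})}\ind_{\tau_{r-1}}
\]
is supported on $\Omega^{\tau_{r-1}}$, where it is the centered version of $\ind_{u_r}$. By telescoping,
\[
\ind_{\tau_j}=\frac{\omega(\tau_j)}{\omega(\tau)}+\sum_{r=1}^j\frac{\omega(\tau_j)}{\omega(\tau_r)}\,g_r\qquad\text{on }\Omega^\tau .
\]
Apply the Cauchy--Schwarz inequality, then~\eqref{e:gain} $r-1$ times to $g_r$, and then $\omega(\tau_j)/\omega(\tau_r)\le\beta^{j-r}$ from~\eqref{e:marg}. We obtain
\begin{equation}\label{e:tuple}
Q_\ell^\tau(\ind_{\tau_j})\le j\beta^{j-1}\sum_{r=1}^j\frac{\omega(\tau_j)}{\omega(\tau_r)}\,Q^{\tau_{r-1}}_{\ell-j}(\ind_{u_r}).
\end{equation}

We sum over $\tau$ and over ordered tuples, writing $(x)_r$ for the falling factorial. Solutions have at most $M$ elements, so
\[
\sum_{u_{r+1},\dots,u_j}\frac{\omega(\tau_j)}{\omega(\tau_r)}\le(M-i-r)_{j-r}.
\]
Each set of size $i+r-1$ arises as $\tau_{r-1}$ in $(i+r-1)!/i!$ ways, so
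\[
\sum_{|\tau|=i}\ \sum_{u_1,\dots,u_r}Q^{\tau_{r-1}}_{\ell-j}(\ind_{u_r})=\binom Mi(M-i)_r\,S_1(i+r-1,\ell-j).
\]
The left side of~\eqref{e:tuple} sums to $\binom Mi(M-i)_j\,S_j(i,\ell)$, and the lemma follows.
\end{proof}

\section{Uniformly random solutions}\label{s:uniform}

\subsection{Further preliminaries}

\begin{notn}
For $0\le j\le n^2$, let $z_j=z_+e^{-j/(10n)}$ and $\pi_j=\pi_{z_j,\eps_+}$. Let $s_+=(1+\delta/8)\rho n$.
\end{notn}

The density of $\pi_{j+1}$ with respect to $\pi_j$ lies in $[e^{-0.1},e^{0.1}]$. The last measure $\pi_{n^2}$ gives mass $1-e^{-\Omega(n)}$ to $\emptyset$. Because these measures have no bottleneck, they cannot skip over any size.

\begin{lemma}\label{l:slice}
With probability at least $1-n^{-a-1}$, for every integer $0\le s\le s_+$ there is $j$ with $\pi_j[s]\ge n^{-8a-42}$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{t:wp} with $a+4$ in place of $a$ to all the $\pi_j$, and assume the conclusion of Lemma~\ref{l:sizes}. The case $s=0$ is clear, so let $s\ge1$ and $f=\ind\{|\sigma|\ge s\}$. The mean of $f$ is $1-o(1)$ under $\pi_0$ by Lemma~\ref{l:sizes}(b), and $o(1)$ under $\pi_{n^2}$. For the last $j$ at which it is at least $1/3$, it is at most $e^{0.1}/3<2/3$. Since $\mcE_{\pi_j}(f)=s\,\pi_j[s]$,
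\[
2/9\le\Var_{\pi_j}f\le n^{-a-4}+n^{8a+40}\cdot n\,\pi_j[s].\qedhere
\]
\end{proof}

\subsection{Mixing of the Glauber dynamics}

In this subsection we prove Theorem~\ref{t:mixing}. The first lemma compares $\mu$ with an exactly compensated measure.

\begin{lemma}\label{l:compare}
There are $c_1,C_1>0$, depending on $k,\alpha,a$, such that the following holds with probability at least $1-2n^{-a-1}$. Let $s_0$ maximize $Z_s$, and put $z^*=e^{-h(s_0)}$. Then $z^*\le z_+$, and $\pi=\pi_{z^*,0}$ satisfies, for every $s\le M$ and every solution $\sigma$ of size $s$,
\[
\pi[s]\le n^{C_1}e^{-c_1(s-s_0)^2/n},\qquad
\frac1{2n}\,e^{-C_1(s-s_0)^2/n}\le\frac{\mu(\sigma)}{\pi(\sigma)}\le n^{C_1}.
\]
\end{lemma}

The second turns a weak Poincar\'e inequality into mixing from typical starts. It is proved in Appendix~\ref{a:missing}.

\begin{lemma}\label{l:typical}
If $\mu$ satisfies $\WP(A,\zeta)$, then for every $T\ge1$,
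\[
\E_{\sigma\sim\mu}\,\dtv\big(P^T(\sigma,\cdot),\mu\big)\le6\sqrt{\zeta+An^2/T}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:mixing}]
We show that for every $a\ge1$ there is $b'$ such that $\mu$ satisfies $\WP(n^{b'},n^{-a})$ with probability at least $1-n^{-a}$. Given this, replace $a$ by $4a+1$ and apply Lemma~\ref{l:typical} with $T\ge n^{b'+4a+3}$. The average distance is then at most $n^{-2a}$, and Markov's inequality gives the theorem.

Assume the conclusions of Lemmas~\ref{l:sizes} and~\ref{l:compare}, and put $a'=a+C_1+3$. There are at most $n+1$ possible values of $z^*$. By Theorem~\ref{t:wp} and a union bound, we may also assume that $\pi=\pi_{z^*,0}$ satisfies $\WP(n^{8a'+8},n^{-a'})$. The total failure probability is below $n^{-a}$. For $f:\Omega\to[0,1]$,
\[
\Var_\mu f\le\E_\mu(f-\E_\pi f)^2\le\mu(|\sigma|>M)+n^{C_1}\Var_\pi f
\le2n^{-a-3}+n^{C_1+8a'+8}\,\mcE_\pi(f).
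\]
Split the sum defining $\mcE_\pi(f)$ according to whether $(|\sigma|-s_0)^2\le Jn\ln n$, for a constant $J$. Lemma~\ref{l:compare} gives
\[
\mcE_\pi(f)\le2n^{1+C_1J}\,\mcE_\mu(f)+2n^{2+C_1-c_1J}.
\]
For $J$ large, the last term contributes at most $n^{-a-1}$ to the variance.
\end{proof}

\subsubsection{Proof of Lemma~\ref{l:compare}}

\begin{proof}
Assume the conclusions of Lemmas~\ref{l:sizes} and~\ref{l:slice}. Since $\mu[s_0]\ge1/(n+1)$, Lemma~\ref{l:sizes}(c) gives $|s_0-\rho n|\le\delta^3\rho n$. Hence $h(s_0)\ge y-\delta^2$ and $z^*\le z_+$.

Let $G(s)=\sum_{j<s}\ln(1+\eps_+j/n)$. For $0\le s\le M$ define
\begin{align*}
R_H(s)&=H(s)-H(s_0)-(s-s_0)h(s_0),\\
R_G(s)&=G(s)-G(s_0)-(s-s_0)\ln(1+\eps_+s_0/n).
\end{align*}
The second differences of $H$ are nonnegative and $O(1/n)$. Those of $G$ lie between $\eps_+/(2n)$ and $\eps_+/n$. So both remainders are nonnegative and $O((s-s_0)^2/n)$, and $R_G(s)\ge\eps_+(s-s_0)^2/(4n)-1$. By the choice of $z^*$,
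\begin{equation}\label{e:pis}
\frac{\pi[s]}{\pi[s_0]}=\frac{Z_s}{Z_{s_0}}\,e^{R_H(s)}\le e^{R_H(s)}.
\end{equation}

Put $F(s)=\ln(\pi[s]/\pi[s_0])+R_G(s)$, allowing the value $-\infty$. Then $F(s_0)=0$ and $F(s)\le O((s-s_0)^2/n)$. Moreover, for every $j$, the function $F(s)$ differs from $\ln\pi_j[s]$ by an affine function of $s$.

Let $L=\lceil\sqrt{n\ln n}\rceil$ and $s_1=s_0+L\le s_+$. Lemma~\ref{l:slice} provides $j$ with $\ln\pi_j[s]\le\ln\pi_j[s_1]+O(\ln n)$ for all $s$. So there is a slope $\gamma$ with
\[
F(s)\le F(s_1)+\gamma(s-s_1)+O(\ln n)\qquad(0\le s\le M).
\]
We have $F(s_1)\le O(\ln n)$, and taking $s=s_0$ shows that $\gamma L\le O(\ln n)$. Hence
\[
F(s)\le O(\ln n)\big(1+|s-s_0|/L\big)
\]
for $s\ge s_1$. The same bound holds for $s\le s_0-L$ by the symmetric argument, and for $|s-s_0|\le L$ directly. Subtracting $R_G$, we get
\[
\ln\frac{\pi[s]}{\pi[s_0]}\le O(\ln n)+O\Big(|s-s_0|\sqrt{\tfrac{\ln n}n}\Big)-\frac{\eps_+(s-s_0)^2}{4n}\le O(\ln n)-\frac{\eps_+(s-s_0)^2}{8n}.
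\]
This is the first claim, as $\pi[s_0]\le1$. Summing over $s$ also gives $\pi[s_0]\ge n^{-O(1)}$. Finally,~\eqref{e:pis} gives $\mu(\sigma)/\pi(\sigma)=e^{-R_H(s)}\mu[s_0]/\pi[s_0]$, and the second claim follows.
\end{proof}

\subsection{Sampling and counting via annealing}

We now prove Theorem~\ref{t:sampling}, using Algorithm~\ref{alg:anneal} to sample from the measures $\pi_j$. The analysis of annealing from a weak Poincar\'e inequality follows~\cite{HMRW24}.

\begin{algorithm}[ht]
\caption{Sampling from a reweighted measure}\label{alg:anneal}
\KwIn{A monotone $k$-CNF $\Phi$, an index $0\le j^*\le n^2$, and a number of steps $T$}
$\sigma\gets\emptyset$\;
\For{$j=n^2-1,\,n^2-2,\,\dots,\,j^*$}{
Run $T$ steps of the Glauber dynamics for $\pi_j$ from $\sigma$, and call the result $\sigma$\;
}
\KwOut{$\sigma$}
\end{algorithm}

\begin{lemma}\label{l:anneal}
If every $\pi_j$ satisfies $\WP(A,\zeta)$, then the output of Algorithm~\ref{alg:anneal} is within total variation distance $n^2\sqrt{\zeta+3nA/T}+e^{-\Omega(n)}$ of $\pi_{j^*}$.
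\end{lemma}

\begin{proof}
Let $P_j$ be the Glauber dynamics for $\pi_j$. It is an average of orthogonal projections in $L^2(\pi_j)$, so $P_j^2\preceq P_j$. Since $\pi_j(\sigma)\le2\pi_j(\sigma-v)$, every $g$ satisfies
\[
\Var_{\pi_j}g-\Var_{\pi_j}(P_jg)\ge\E_{\pi_j}\big[g\,(I-P_j)g\big]\ge\mcE_{\pi_j}(g)/(3n).
\]
Take $g=\pi_{j+1}/(2\pi_j)$, which has values in $[0,1]$. Some $t<T$ has $\mcE_{\pi_j}(P_j^tg)\le3n/T$, and therefore $\Var_{\pi_j}(P_j^Tg)\le\zeta+3nA/T$. The density of $\pi_{j+1}P_j^T$ with respect to $\pi_j$ is $2P_j^Tg$, so $\dtv(\pi_{j+1}P_j^T,\pi_j)\le\sqrt{\zeta+3nA/T}$. Markov kernels do not increase total variation distance, so these errors add over the stages.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sampling}]
Assume the conclusions of Lemmas~\ref{l:sizes} and~\ref{l:slice}, and put $c=8a+42$. We first suppose that exact samples from each $\pi_j$ are available.

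Let $\mcZ_j$ be the normalizing constant of $\pi_j$. Then $\mcZ_{n^2}=1+e^{-\Omega(n)}$, and $\mcZ_{j+1}/\mcZ_j$ is the mean under $\pi_j$ of $e^{-|\sigma|/(10n)}\in[e^{-0.1},1]$. By Hoeffding's inequality, $n^{Ca}$ samples determine every $\mcZ_j$ within relative error $n^{-a-2}$, and every $\pi_j[s]$ within additive error $n^{-c-a-2}$, except with probability $e^{-n}$.

For each $s\le s_+$, choose the $j$ with the largest estimate of $\pi_j[s]$. Then $\pi_j[s]\ge n^{-c}/2$, and the identity
\[
Z_s=\pi_j[s]\,\mcZ_j/W_{z_j,\eps_+}(s)
\]
gives $Z_s$ within relative error $O(n^{-a-2})$. Conditioned on its size, a sample from $\pi_j$ is uniform. Among $n^{c+2}$ further samples, one has size $s$ except with probability $e^{-n}$, and we return the first such sample. This proves (3).

By Lemma~\ref{l:sizes}(c), the sizes $s\le s_+$ account for all but an $e^{-\Omega(n)}$ fraction of $\Omega$. Summing the estimates of $Z_s$ gives (2). Choosing $s$ with probability proportional to its estimate, and then sampling a solution of that size, gives (1).

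The procedure uses at most $n^{Ca}$ samples, with $C$ absolute. We produce them with Algorithm~\ref{alg:anneal}. Apply Theorem~\ref{t:wp} to all the $\pi_j$ with $a$ replaced by a large absolute multiple of $a$. By Lemma~\ref{l:anneal}, running time $n^{C'a}$ with $C'$ absolute suffices to couple all the samples with exact ones, except with probability $n^{-a-1}$.
\end{proof}

\appendix

\section{Sizes of solutions in random monotone \texorpdfstring{$k$}{k}-CNFs}\label{a:sizes}

Here we prove Lemma~\ref{l:sizes}. Put $\eta=\delta^{10}$ and $z_-=e^{-y}$. Throughout, $z\in\{z_-,z_+\}$ and $\bar s=nz/(1+z)$. Thus $\bar s=\rho n$ for $z=z_-$, and $(1+\delta/6)\rho n\le\bar s\le(1+\delta/2)\rho n$ for $z=z_+$. For $s\le M$ we have $W_{z,0}(s)\,\E Z_s=\binom nsz^s$. We will use the Chernoff bound
\begin{equation}\label{e:chernoff}
\sum_{|s-\bar s|\ge\gamma\rho n}\binom nsz^s\le2(1+z)^ne^{-\gamma^2\rho n/3}\qquad(0<\gamma\le1).
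\end{equation}
The main step is to show that the partition function is not much smaller than its mean.

\begin{lemma}\label{l:lower}
Let $\eps=0$. With probability $1-e^{-\Omega(n)}$, we have $\ln\mcZ(\Phi)\ge n\ln(1+z)-2\eta\rho n$.
\end{lemma}

\begin{proof}
Let $\Phi_N$ consist of the clauses inside $[N]$. Let $\mcZ_N=\mcZ(\Phi_N)$, and let $\nu_N$ be the corresponding reweighted measure. We prove by induction on $N$ that
\begin{equation}\label{e:mean}
\E\ln\mcZ_N\ge N\big(\ln(1+z)-\eta\rho\big).
\end{equation}
This is trivial for $N=0$, so assume it for some $N\le n$.

By~\eqref{e:ratio}, changing the clauses with a given largest variable changes $\ln\mcZ_N$ by at most $\ln3$. The bounded differences inequality therefore gives
\begin{equation}\label{e:conc}
\P\big(\ln\mcZ_N<N\ln(1+z)-2\eta\rho n\big)\le e^{-\eta^2\rho^2n}.
\end{equation}
For $N=n$ this is the lemma, so suppose $N<n$. The expected weight of the solutions of $\Phi_N$ of size $M$ is
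\[
\binom NMz^M\le(1+z)^N\,\P\Big(\Bin\Big(n,\frac z{1+z}\Big)\ge M\Big)\le(1+z)^Ne^{-\delta^2\rho n/20}.
\]
With~\eqref{e:conc}, this shows that $\E\,\nu_N[M]=e^{-\Omega(n)}$ uniformly in $N$.

Now add the variable $v=N+1$. We have $\mcZ_{N+1}=(1+z\xi)\mcZ_N$, where $\xi=\E_{\nu_N}[\Lambda_v\ind\{|\sigma|<M\}]$. By~\eqref{e:expand}, $\E[\xi\mid\Phi_N]=1-\nu_N[M]$. By~\eqref{e:marg} with $t=1$, we have $\nu_N(U\subseteq\sigma)\le\beta^{|U|}$. So orthogonality, \eqref{e:count} and Lemma~\ref{l:X} give
\begin{align*}
\Var(\xi\mid\Phi_N)&\le\sum_{\mcF\ne\emptyset}\E\chi_\mcF^2\;\beta^{|\bigcup\mcF|}\,\nu_N\Big(\bigcup\mcF\subseteq\sigma\Big)\\
&\le e^{h(M)}\,\E\big[\beta^{X_0}\ind\{X_0\ge1\}\big]\le e^{h(M)}e^{-(k+y)/15}.
\end{align*}
Hence $z^2\Var(\xi\mid\Phi_N)\le6\rho e^{-(k+y)/15}\le\eta\rho$ for $k+y$ large. The second derivative of $\ln(1+x)$ is at least $-1$ on $[0,\infty)$, so
\[
\E\ln(1+z\xi)\ge\ln(1+z)-z\,\E\,\nu_N[M]-\eta\rho/2\ge\ln(1+z)-\eta\rho .
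\]
This proves~\eqref{e:mean} for $N+1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:sizes}]
For $\eps\in\{0,\eps_+\}$ we have $W_{z,0}\le W_{z,\eps}\le e^{\eta\rho n}W_{z,0}$. Combine Lemma~\ref{l:lower} with~\eqref{e:chernoff} for $\gamma=\delta^4$ and Markov's inequality. With probability $1-e^{-\Omega(n)}$,
\begin{equation}\label{e:window}
\pi_{z,\eps}\big(\big||\sigma|-\bar s\big|\ge\delta^4\rho n\big)\le2\exp\big((4\eta-\delta^8/3)\rho n\big)=e^{-\Omega(n)}.
\end{equation}
Taking $z=z_+$ gives (b), and also (a) for this value of $z$. Part (a) for smaller $z$ follows, because decreasing $z$ makes $|\sigma|$ stochastically smaller.

For (c), take $z=z_-$ and let $\varphi(x)=dx^k/k-yx$. This function is convex with its minimum at $\rho$, and $H(s)-ys=n\varphi(s/n)+O(1)$. If $|x-\rho|\le\delta^4\rho$, then $\varphi''(x)\le2ky/\rho$, so $\varphi(x)\le\varphi(\rho)+\delta^7\rho$. Since $W_{z,0}(s)=e^{H(s)-ys}$ for $s\le M$, Lemma~\ref{l:lower} and~\eqref{e:window} give, with probability $1-e^{-\Omega(n)}$,
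\[
|\Omega|\ge(1+z)^n\exp\big(-n\varphi(\rho)-(\delta^7+2\eta)\rho n-O(1)\big).
\]
On the other hand, $\E Z_s\le\binom nsz^se^{-n\varphi(\rho)+O(1)}$ for every $s\le n$. By~\eqref{e:chernoff} with $\gamma=\delta^3$ and Markov's inequality, with probability $1-e^{-\Omega(n)}$ the fraction of solutions with $\big||\sigma|-\rho n\big|>\delta^3\rho n$ is at most
\[
\exp\big((-\delta^6/3+\delta^7+3\eta)\rho n+O(1)\big)=e^{-\Omega(n)}.\qedhere
\]
\end{proof}

\section{Missing proofs in Sections~\ref{s:reweighted} and~\ref{s:uniform}}\label{a:missing}

\begin{proof}[Proof of Lemma~\ref{l:X}]
Let $x\in(0,1)$. For $i<r\le M$, consider the event that some chosen set has largest element $r$. These events are independent, and the $r$th has probability
\[
1-e^{-(h(r)-h(r-1))}\ge\tfrac12\big(h(r)-h(r-1)\big).
\]
At most $X_i$ of them occur. Since $h(i)/h(M)\le i/M$ and $h(M)\ge y$,
\begin{equation}\label{e:X1}
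\E x^{X_i}\le\exp\big(-(1-x)(h(M)-h(i))/2\big)\le e^{-(1-x)qy/2}.
\end{equation}

Next, $x^{X_i}\ind\{X_i\ge1\}$ is at most the sum of $x^{|e\setminus[i]|}$ over the chosen sets $e$. The expected number of chosen sets is at most $h(M)\le y+1$. For a uniform $(k-1)$-subset $e$ of $[M]$, the mean of $x^{|e\setminus[i]|}$ is at most its value for sampling with replacement~\cite[Theorem~4]{Hoe63}. Hence
\begin{equation}\label{e:X2}
\E\big[x^{X_i}\ind\{X_i\ge1\}\big]\le(y+1)\big(1-(1-x)q\big)^{k-1}\le(y+1)e^{-(1-x)(k-1)q}.
\end{equation}

For integers $j\ge0$ we have $j^2\beta^{j/2}\le C\beta^{j/4}\ind\{j\ge1\}$. Take $x=\beta^{1/4}$ in~\eqref{e:X1} and~\eqref{e:X2}, and use $qe^{-\lambda q}\le1/\lambda$ for $\lambda>0$. This gives
\[
q\,\E\big[X_i^2\beta^{X_i/2}\big]\le C\min\Big\{\frac1y,\frac{y+1}k\Big\}.
\]
The first claim follows by using the first term if $y\ge\sqrt k$ and the second otherwise.

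If $X_0\ge1$, then $X_0\ge k-1$. By~\eqref{e:X1} with $x=\sqrt\beta$,
\[
\E\big[\beta^{X_0}\ind\{X_0\ge1\}\big]\le\beta^{(k-1)/2}e^{-(1-\sqrt\beta)y/2}\le e^{-(k+y)/15}.
\]
Finally, $X_i$ is at most $k-1$ times the number of chosen sets, so $\E\beta^{-X_i}\le\exp\big((y+1)\beta^{-(k-1)}\big)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:typical}]
For $g\ge0$ write $\Ent g=\E g\ln g-\E g\ln\E g$. Under any probability measure $\Ent g\ge\Var\sqrt g$. Indeed, if $\E g=1$, then $\ln x\ge1-1/x$ gives $\E g\ln g\ge2(1-\E\sqrt g)\ge1-(\E\sqrt g)^2$.

Write $P=\frac1n\sum_vP_v$, where $P_v$ resamples $v$. Let $\Ent_v$ and $\Var_v$ denote entropy and variance under $\mu$ conditioned on all variables but $v$. By convexity of $\Ent_\mu$,
\begin{equation}\label{e:entropy}
\Ent_\mu g-\Ent_\mu(Pg)\ge\frac1n\sum_v\E_\mu\Ent_vg\ge\frac1n\sum_v\E_\mu\Var_v\sqrt g=\frac1{2n}\,\mcE_\mu(\sqrt g).
\end{equation}
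Apply this to $g(\sigma)=P^t(\sigma,\xi)/\mu(\xi)$, average over $\xi\sim\mu$, and sum over $t<T$. The entropy at $t=0$ is $\ln|\Omega|\le n$. So there is $t<T$ such that
\begin{equation}\label{e:hell}
\sum_\sigma\mu(\sigma)\sum_{v\in\sigma}\Delta(\sigma,\sigma-v)\le\frac{2n^2}T,\qquad
\Delta(\sigma,\sigma'):=\sum_\xi\Big(\sqrt{P^t(\sigma,\xi)}-\sqrt{P^t(\sigma',\xi)}\Big)^2 .
\end{equation}

We turn $\Delta\in[0,2]$ into a bounded test function. Let $(\gamma_\xi)_{\xi\in\Omega}$ be independent standard Gaussians, let $\vartheta$ be an independent uniform angle, and put
\[
f(\sigma)=\frac12+\frac12\cos\Big(\vartheta+\sum_\xi\gamma_\xi\sqrt{P^t(\sigma,\xi)}\Big)\in[0,1].
\]
Then $\E(f(\sigma)-f(\sigma'))^2=\frac14(1-e^{-\Delta(\sigma,\sigma')/2})$, which lies between $\Delta(\sigma,\sigma')/16$ and $\Delta(\sigma,\sigma')/8$. Apply $\WP(A,\zeta)$ to $f$, take expectations, and use~\eqref{e:hell}. For independent $\sigma,\sigma'\sim\mu$ we obtain
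\[
\E\,\Delta(\sigma,\sigma')\le32\zeta+8An^2/T.
\]
Now $\dtv(P^t(\sigma,\cdot),P^t(\sigma',\cdot))\le\sqrt{\Delta(\sigma,\sigma')}$, and $\mu$ is the average of $P^t(\sigma',\cdot)$ over $\sigma'\sim\mu$. This proves the bound at time $t$. The distance to $\mu$ is nonincreasing in time, so it holds at time $T$ as well.
\end{proof}

\end{document}
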